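# The Brownian Castle as a stable phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cannizzaro and Hairer found the Brownian Castle (BC) as the scaling limit of one linear interface model, $0$-Ballistic Deposition. We show that it attracts an open set of nonlinear models. We consider a class of monotone nearest-neighbour rules that are symmetric under $h\mapsto -h$, and attach to each rule an explicit number $w$. If $w<0$, the interface converges to BC under the $1:1:2$ scaling, with a logarithmic correction that we identify exactly. One example is ballistic deposition balanced by ballistic erosion, whose variance is asymptotic to $t\log^2t/(4\pi^2)$. If $w>0$, there is a sharp transition at a finite slope. Below it the variance has the Edwards–Wilkinson order $\sqrt t$, and we obtain the Edwards–Wilkinson limit when the mean drift is linear. Above it the interface converges to a castle built from the Arratia flow. No explicit invariant measure or exact duality is used for the nonlinear dynamics.

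**Contents.** 1 Introduction · 2 Comparison with a voter model · 3 Stationary states and steep slopes · 4 Convergence to the Brownian Castle · 5 The Edwards–Wilkinson phase

## 1 Introduction

A random interface in $1+1$ dimensions with smoothing and short-range noise is usually assigned to one of two universality classes. If its speed depends on its slope, as for Ballistic Deposition (BD) [Vol], one expects the Kardar–Parisi–Zhang (KPZ) class [KPZ]. Otherwise one expects the Edwards–Wilkinson (EW) class [EW], in which the height has variance of order $\sqrt t$.

While looking for a family of models that joins BD to the EW class, Cannizzaro and Hairer [CH] met a third behaviour. In their $0$-Ballistic Deposition ($0$-BD) model, each height either copies a neighbour or increases by one. It converges under the $1:1:2$ scaling to a discontinuous process, the Brownian Castle. They proposed that BC governs a universality class of its own, and asked which features place a model in it.

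Their proof uses the linearity of $0$-BD: each height is a sum of independent variables along a backward random walk. It therefore leaves open whether BC survives any nonlinearity. We show that it does, and we locate the boundary of its basin within a natural class of rules.

The following model is a good one to keep in mind. At rate $1$ a brick falls on the site $x$ and may stick to one neighbour $y$, chosen at random. At the same rate the upside-down move takes place:
$$h(x)\mapsto\max\{h(x)+1,\,h(y)\},\qquad h(x)\mapsto\min\{h(x)-1,\,h(y)\}.\tag{1.1}$$
By symmetry the speed vanishes at every slope, so this is an obvious candidate for an EW relative of BD. It turns out to converge to the Brownian Castle.

### 1.1 The Brownian Castle and a class of nonlinear rules

We recall the finite-dimensional distributions of BC started from $\mathfrak h_0$ [CH, Def. 1.1]. Run coalescing standard Brownian motions $B^{t,x}$ backwards from finitely many points $(t,x)$ down to time $0$. Give each edge of the resulting forest an independent centred Gaussian variable whose variance is the duration of the edge. The height at $(t,x)$ is $\mathfrak h_0(B^{t,x}(0))$ plus the sum of the variables along $B^{t,x}$.

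**Definition 1.1.** A *rule* is a finite family of moves $\psi_i:\mathbb R\to\mathbb R$ and rates $\nu_i>0$ with the following properties.

- **(A1)** Both $\psi_i(u)$ and $u-\psi_i(u)$ are non-decreasing in $u$.
- **(A2)** There is an involution $i\mapsto\bar\imath$ with $\nu_{\bar\imath}=\nu_i$ and $\psi_{\bar\imath}(u)=-\psi_i(-u)$.
- **(A3)** For some $K>0$, on each of $[K,\infty)$ and $(-\infty,-K]$, either $\psi_i(u)$ or $u-\psi_i(u)$ is constant. We write $\mathcal C$ for the set of $i$ such that $u-\psi_i(u)$ is constant on $[K,\infty)$.
- **(A4)** $D:=\sum_{i\in\mathcal C}\nu_i>0$, and $\inf\psi_i>0$ for some $i$.

The associated interface $h:\mathbb R_+\times\mathbb Z\to\mathbb R$ evolves as follows. For every ordered pair $(x,y)$ of neighbours and every $i$, at rate $\nu_i$,
$$h(x)\mapsto h(x)+\psi_i\big(h(y)-h(x)\big).$$

Condition (A1) is monotonicity and (A2) is the symmetry $h\mapsto-h$. By (A3), a site next to a high cliff either stays where it is or copies its neighbour, up to a bounded error. Condition (A4) provides horizontal and vertical fluctuations. The phase is decided by the sum of the bounded errors,
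$$w:=\sum_{i\in\mathcal C}\nu_i\big(K-\psi_i(K)\big)+\sum_{i\notin\mathcal C}\nu_i\,\psi_i(K).\tag{1.2}$$
This is the rate at which the dynamics wears down the top of a high cliff and fills in its foot.

For (1.1), the moves are $\max\{1,u\}$ and $\min\{-1,u\}$, with rates $\frac12$. Hence $D=\frac12$ and $w=-\frac12$. A second example is the family
$$h(x)\mapsto\max\{h(x),h(y)\}+c,\qquad \min\{h(x),h(y)\}-c,\qquad h(x)+1,\qquad h(x)-1,\tag{1.3}$$
with all four rates equal to $\frac12$. Here $D=\frac12$ and $w=-c$. At $c=0$ this process has the law of $0$-BD with symmetric vertical steps.

### 1.2 Main results

Let $h^\rho$ be the interface started from $x\mapsto\rho x$. Set
$$k^\rho(t,x)=h^\rho(t,x)-\rho x,\qquad V_\rho(t)=\mathbb E\,k^\rho(t,0)^2,\qquad \ell_N=\sqrt{2DN}.$$
All scaling limits are in the sense of finite-dimensional distributions on $(0,\infty)\times\mathbb R$.

**Theorem 1.2.** *Let $w<0$.*

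*(a) As $t\to\infty$,*
$$V_0(t)\sim\frac{w^2}{2\pi^2D}\,t\log^2t.$$

*(b) Let $\mathfrak h_0$ be bounded and càdlàg, let $a_N=\frac{|w|}{\pi\sqrt{2D}}\sqrt N\log N$, and start $h_N$ from $x\mapsto a_N\mathfrak h_0(x/\ell_N)$. Then $a_N^{-1}h_N(Nt,\lfloor\ell_Nx\rfloor)$ converges to the Brownian Castle started from $\mathfrak h_0$.*

Since $w<0$ is an open condition, no tuning is needed within our class. For the model (1.1) started flat, the statement is that
$$\frac{2\pi}{\sqrt N\log N}\,h\big(Nt,\lfloor\sqrt Nx\rfloor\big)\longrightarrow \mathrm{BC}.$$

**Theorem 1.3.** *Let $w>0$. There is a critical slope $\rho_*\in(0,\infty)$ such that the following holds.*

*(a) If $|\rho|<\rho_*$, then $V_\rho(t)\approx\sqrt t$ for $t\ge1$.*

*(b) If $|\rho|=\rho_*$, then $V_\rho(t)=o(t)$.*

*(c) If $|\rho|>\rho_*$, then $\ell_N^{-1}k^\rho(Nt,\lfloor\ell_Nx\rfloor)$ converges to $\alpha\,(B^{t,x}(0)-x)$, where $\alpha=\rho-\rho_*\operatorname{sgn}\rho$. Moreover $V_\rho(t)\sim2D\alpha^2t$.*

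*(d) If $\sum_i\nu_i\psi_i(u)=Du$ for all $u$, then $\rho_*=w/(2D)$. In this case, for $|\rho|<\rho_*$, the field $N^{-1/4}k^\rho(Nt,\lfloor\sqrt Nx\rfloor)$ converges to the solution of*
$$\partial_t\mathfrak h=D\,\partial_x^2\mathfrak h+\sqrt{2\bar q}\;\xi,\qquad\mathfrak h(0,\cdot)=0,$$
*where $\xi$ is space-time white noise and $\bar q=\bar q(\rho)\in(0,\infty)$.*

Part (d) applies to (1.3). Started flat, this family converges to EW for $c<0$, and to BC with variance $c^2t\log^2t/\pi^2$ for $c>0$. Thus $0$-BD is the critical point between the two phases.

### 1.3 The mechanism, earlier work and further remarks

The role of $w$ comes from the identity $V_0'=-2w\,m+O(1)$, where $m(t)=\mathbb E|h^0(t,1)-h^0(t,0)|$. Suppose that $w<0$ and that the interface looks like a castle with $V_0(t)=\sigma^2t$. Its increments are then approximately Cauchy, so each dyadic scale adds an amount of order $\sigma$ to $m$. In other words,
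$$\sigma^2\simeq2|w|\,m,\qquad \frac{dm}{d\log t}\simeq\frac{\sigma}{\pi\sqrt{2D}}.$$
These relations give Theorem 1.2(a). They also explain stability. The total variation $m$ is collected from many small scales, so it self-averages and acts as vertical noise. Every other effect of the nonlinearity is smaller by a factor close to $\sigma$.

In [CH] it is suggested that the BC class consists of the models with horizontal and vertical fluctuations and no smoothing. Our results modify this picture in two ways. Models that sharpen their cliffs belong to the class, after a logarithmic correction. And smoothing does not always restore EW behaviour, by Theorem 1.3(c). The scaling properties of BC are studied further in [SSLD], where the question of where to find this class is raised again. We know of no earlier proof that a nonlinear model converges to BC.

The transition in Theorem 1.3 is the counterpart of the condensation transition predicted for the aggregation–chipping model by Majumdar, Krishnamurthy and Barma [MKB]. Rajesh and Majumdar [RM] derived its location from the two-point function, and Lemma 2.3 is in the same spirit. EW fluctuations are known for the linear random average process [BRS], and EW-scale variance for recursions with product invariant measures and affine mean [KSZ]. Representing the difference of two solutions by random walks is a standard device, see for instance [HS]. The product martingale in Lemma 2.1 is a variant of the inversion count of Cox and Durrett [CD].

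Several questions are not settled here. We do not treat general rules with $w=0$, and we do not identify the limit at $|\rho|=\rho_*$. For nonlinear mean drift and $|\rho|<\rho_*$ we obtain the order of the variance, but not the Gaussian limit. Our topology is weaker than the one used for $0$-BD in [CH]. Finally, our moves inspect one neighbour at a time, whereas the BD rule in [CH] inspects both at once.

### 1.4 Outline of the paper

Section 2 represents the difference of two solutions by a voter model and collects the basic identities. Section 3 studies stationary states and proves Theorem 1.3(b) and (c). Section 4 proves Theorem 1.2 through an approximate duality. Section 5 proves Theorem 1.3(a) and (d) by an induction over scales.

### Notations

We write $\nabla f(x)=f(x+1)-f(x)$ and $u=\nabla h$. An omitted spatial argument equals $0$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb P)$. The relation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Constants depend on the rule, on moment exponents, on a bound for $|\rho|$, and on parameters declared to be fixed. We set
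$$j(u)=\sum_i\nu_i\psi_i(u),\qquad q(u)=\sum_i\nu_i\psi_i(u)^2,\qquad e(u)=uj(u)-q(u).$$
By (A1)–(A4), $j$ is odd and non-decreasing, $q(u)\approx1+u^2$, and the functions
$$\varphi(u):=j(u)-Du\qquad\text{and}\qquad e(u)-w|u|\tag{1.4}$$
are bounded and Lipschitz.

## 2 Comparison with a voter model

In this section we collect the tools that do not depend on the sign of $w$.

We realise the dynamics with independent Poisson clocks $(x\leftarrow y,i)$ of rate $\nu_i$. Almost surely, $h(t,x)$ is a continuous non-decreasing function of finitely many initial values, and it commutes with adding a constant to them. So the process is defined for every initial condition, and its gradient is a Feller process on $\mathbb R^{\mathbb Z}$. The supremum distance between two solutions does not increase.

An update replaces $k^\rho(x)$ by a convex combination of $k^\rho(x)$ and $k^\rho(y)$, plus a bounded term. Hence all moments of $k^\rho(t)$ are finite, locally uniformly in $t$. The field $k^\rho(t,\cdot)$ is stationary and centred, and $-h^\rho$ has the law of $h^{-\rho}$.

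### 2.1 The difference of two solutions

Let $h,h'$ be driven by the same clocks from time $s$ onwards, and let $d=h'-h$. When $(x\leftarrow y,i)$ rings, $d(x)$ is replaced by $(1-\theta)d(x)+\theta d(y)$, where
$$\theta=\frac{\psi_i(v')-\psi_i(v)}{v'-v}\in[0,1],\qquad v=h(y)-h(x),\quad v'=h'(y)-h'(x).$$
If $v=v'$, we take the difference quotient between $v-1$ and $v+1$ instead.

Toss an independent coin at each ring, and say that $x$ *copies* $y$ with probability $\theta$. This happens at rate $(j(v')-j(v))/(v'-v)$. Since $j$ is odd, $y$ copies $x$ at the same rate. We obtain a voter model with adapted, bounded and symmetric rates.

Let $X_t(x)$ be the ancestor at time $s$ of $(t,x)$ in this voter model. It is non-decreasing in $x$. Let $\mathcal G$ be generated by the initial data and all clocks, and $\mathcal F_t$ by the initial data, clocks and coins up to time $t$. Averaging over the coins gives
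$$d(t,x)=\mathbb E\big[d(s,X_t(x))\,\big|\,\mathcal G\big].\tag{2.1}$$
In particular $u^\rho\le u^{\rho'}$ for $\rho\le\rho'$.

The descendants of $y$ form the interval $I_t(y)=(Y_t(y-1),Y_t(y)]$, where $Y_t(y)=\max\{x:X_t(x)\le y\}$. Each $Y_t(y)$ is a martingale with jumps $\pm1$ at bounded rate. We say that $y$ *survives* if $I_t(y)\neq\emptyset$.

**Lemma 2.1.** *Let $\tau=t-s$. The following bounds hold conditionally on $\mathcal F_s$.*

*(a) $\mathbb E|I_t(y)|=1$, and $\|Y_t(y)-y\|_p+\|X_t(x)-x\|_p\lesssim(1+\tau)^{1/2}$ for all $p<\infty$.*

*(b) The probability that $y$ survives is $\lesssim(1+\tau)^{-1/2}$.*

*(c) The probability that $y$ and some $y'$ with $0<|y'-y|\le\ell$ both survive is $\lesssim\ell/(1+\tau)$.*

*Proof.* Part (a) follows from the martingale property, Burkholder's inequality, and the equivalence of $X_t(x)\le y$ with $x\le Y_t(y)$.

For the rest we need a lower bound on the rates. Fix an edge $\{x,x+1\}$ and a unit time interval. We claim that, whatever the past, with probability at least $c>0$ a copy across this edge occurs in the interval before any other copy into $x$ or $x+1$. Indeed, by (A4), a bounded number of rings of one clock $(x+1\leftarrow x,i)$ brings $|u(x)|$ above $K+1$. Once $|v|\ge K+1$, the rate $(j(v')-j(v))/(v'-v)$ is bounded below uniformly in $v'$, by (A3) and (1.4).

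The length $|I(y)|$ is a martingale with jumps $\pm1$, absorbed at $0$. It reaches an integer $M$ with probability at most $1/M$, and it makes at most $M$ jumps on average before hitting $0$ or $M$. By the claim, it avoids both values until time $t$ with probability at most $M/(c\lfloor\tau\rfloor)$. Taking $M\approx\sqrt\tau$ proves (b).

For (c), let $L=|I(y)|$ and $L'=\sum_{y<y'\le y+\ell}|I(y')|$. While both are positive, the two intervals share a boundary. The product $LL'$ plus the number of jumps of this boundary during that period is a martingale. The mean number of such jumps is therefore at most $\ell$. By the claim it is at least $c\lfloor\tau\rfloor\,\mathbb P(L_tL'_t>0)$. The sites to the left of $y$ are treated in the same way. ∎

We will use the mass transport principle: $\mathbb E\sum_yF(0,y)=\mathbb E\sum_xF(x,0)$ for non-negative random $F$ whose law is invariant under diagonal shifts.

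**Lemma 2.2.** *Let $\xi$ be an $\mathcal F_s$-measurable field, and suppose that $(\nabla h(s),\nabla h'(s),\xi)$ is stationary in space. Let $\tau=t-s$.*

*(a) $\xi(X_t(0))$ has the law of $\xi(0)$.*

*(b) For $p\ge1$ and $b\ge0$,*
$$\mathbb E\big(|\xi(X_t(1))-\xi(X_t(0))|-2b\big)_+^p\lesssim(1+\tau)^{-1/2}\,\mathbb E(|\xi|-b)_+^p.$$

*(c) For every integer $\ell\ge1$,*
$$\mathbb E|\nabla d(t)|\le\frac1\ell\,\mathbb E|d(s,\ell)-d(s,0)|+\frac{C}{\ell\sqrt{1+\tau}}\sum_{0\le y<\ell}\mathbb E|d(s,y)-d(s,0)|.$$

*(d) If $d(s,x)=\xi(x)-\varepsilon x$ with $\varepsilon>0$, then $\mathbb E(\nabla d(t))_+\lesssim\mathbb E\xi^2/(\varepsilon(1+\tau))$.*

*Proof.* Mass transport gives $\mathbb Ef(\xi(X_t(0)))=\mathbb E[f(\xi(0))|I_t(0)|]$, which proves (a). Every non-empty interval has one left end and one right end. Hence, for a non-negative shift-covariant field $F$,
$$\mathbb E\big[(F(X_t(0))+F(X_t(1)));\,X_t(0)\ne X_t(1)\big]=2\,\mathbb E[F(0);\,0\text{ survives}].\tag{2.2}$$
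Taking $F=(|\xi|-b)_+^p$ and using Lemma 2.1(b) proves (b).

For (c), write $d(s)=\bar d+\xi'$, where $\bar d(x)=\ell^{-1}\sum_{0\le y<\ell}d(s,x+y)$, and insert this in (2.1). The field $\xi'$ is stationary, so (b) applies to it. Each edge lies between $X_t(x)$ and $X_t(x+1)$ for exactly one $x$. By mass transport, $\bar d$ therefore contributes at most $\mathbb E|\nabla\bar d|$.

For (d), let $y=X_t(0)<y'=X_t(1)$. Then $(\xi(y')-\xi(y)-\varepsilon(y'-y))_+\le F(y)+F(y')$, where $F(z)$ equals $2|\xi(z)|$ if another site within distance $2|\xi(z)|/\varepsilon$ of $z$ survives, and $0$ otherwise. Now apply (2.1), (2.2) and Lemma 2.1(c). ∎

We will often *restart* the dynamics. Given $T\le t$, let $u^{[T]}(t)$ be the gradient at time $t$ of the solution started from $x\mapsto\rho x$ at time $t-T$. It has the law of $u^\rho(T)$ and is independent of $\mathcal F_{t-T}$. The difference between $h^\rho$ and the restarted solution at time $t-T$ is $k^\rho(t-T)$. Apply Lemma 2.2(b) to solutions of successive ages $T,2T,4T,\dots,t$. For $1\le T\le t$ and $p\ge1$, this gives
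$$\|u^\rho(t)-u^{[T]}(t)\|_p\lesssim\sum_{T'\in\{T,2T,4T,\dots\},\ T'< t}(T')^{-1/(2p)}\sup_{r\le T'}\|k^\rho(r)\|_p.\tag{2.3}$$

### 2.2 Three identities

Let $g$ be the linear voter model, started from $g(0,x)=x$, that follows the clocks which move high upward cliffs. That is, $g(x)$ copies $g(x+1)$ at the rings of $(x\leftarrow x+1,i)$ with $i\in\mathcal C$, and $g(x+1)$ copies $g(x)$ at the rings of $(x+1\leftarrow x,i)$ with $\bar\imath\in\mathcal C$. Then $\gamma(t,x)=g(t,x)-x$ is the displacement of a backward coalescing walk that jumps to each neighbour at rate $D$. Set $\Gamma_\rho(t)=\mathbb E[k^\rho(t)\gamma(t)]$.

**Lemma 2.3.** *With $u=u^\rho(t)$,*
$$V_\rho'(t)=2\,\mathbb E[\rho j(u)-e(u)],\qquad\Gamma_\rho'(t)\ge D\rho+\mathbb Ej(u)-w.$$

*Proof.* The drift of $k^\rho(x)$ is $j(u(x))-j(u(x-1))$, and its bracket grows at rate $q(u(x))+q(u(x-1))$. Summation by parts gives $V_\rho'=-2\mathbb E[(u-\rho)j(u)]+2\mathbb Eq(u)$, which is the first claim. In the same way,
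$$\Gamma_\rho'=-D\,\mathbb E[(u-\rho)\nabla g]-\mathbb E[(\nabla g-1)j(u)]+2\,\mathbb E\Big[\nabla g\sum_{i\in\mathcal C}\nu_i\psi_i(u)\Big]=D\rho+\mathbb Ej(u)-\mathbb E[\chi(u)\nabla g],$$
where $\chi(u)=\sum_{i\in\mathcal C}\nu_i(u-\psi_i(u))+\sum_{i\notin\mathcal C}\nu_i\psi_i(u)$. The function $\chi$ is non-decreasing and equals $w$ on $[K,\infty)$. Since $\nabla g\ge0$ has mean $1$, the last expectation is at most $w$. ∎

**Lemma 2.4.** *One has*
$$V_\rho(t)\approx\int_0^t(1+t-r)^{-1/2}\big(1+\mathbb E\,u^\rho(r)^2\big)\,dr.$$

*Proof.* We use the Clark–Ocone variance formula [LP]. For a square-integrable functional $F$ of a Poisson process with intensity $dr\otimes\lambda(dz)$, it reads
$$\operatorname{Var}F=\iint\mathbb E\big[\mathbb E[D_{r,z}F\mid\mathcal F_r]^2\big]\,\lambda(dz)\,dr,$$
where $D_{r,z}F$ is the effect of adding the point $(r,z)$.

Add a ring of $(y\leftarrow y',i)$ at time $r$, and let $v=h(r,y')-h(r,y)$. By (2.1), the conditional mean of its effect on $h(t,x)$ is $\psi_i(v)\pi(x)$, where $\pi(x)=\mathbb P(x\in I_t(y)\mid\mathcal F_r)$. By translation invariance we may sum over $x$ instead of $y$. It thus suffices to show that $\sum_x\pi(x)^2\approx(1+t-r)^{-1/2}$.

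By Lemma 2.1, $\pi$ has total mass $1$ and is $\lesssim(1+t-r)^{-1/2}$, which gives the upper bound. The drift of $\sum_{x\in I(y)}|x-y|$ is bounded, and it vanishes once $I(y)$ is empty. Lemma 2.1(b) therefore gives $\sum_x|x-y|\pi(x)\lesssim(1+t-r)^{1/2}$. The lower bound follows from the Markov and Cauchy–Schwarz inequalities. ∎

The next identity separates the voter part of the generator from the rest.

**Lemma 2.5.** *Let $f\in C^2(\mathbb R)$, $a,b\in\mathbb R$ and $v=b-a$. Then*
$$\sum_i\nu_i\big[f(a+\psi_i(v))-f(a)\big]=D\big(f(b)-f(a)\big)+\frac{\varphi(v)}2\big(f'(a)+f'(b)\big)-\frac w2\operatorname{sgn}(v)\big(f'(b)-f'(a)\big)+O(\sup|f''|),$$
*where the supremum is over points within a bounded distance of $\{a,b\}$.*

*Proof.* If $|v|\le K$, both sides equal $j(v)f'(a)$ up to the error. If $v\ge K$, expand around $b$ for $i\in\mathcal C$ and around $a$ otherwise. This gives $D(f(b)-f(a))+b_1f'(b)+b_0f'(a)$ up to the error, with $b_0+b_1=\varphi(v)$ and $b_0-b_1=w$. The case $v\le-K$ follows from (A2). ∎

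The second term on the right is odd under the exchange of $a$ and $b$. The third is even, and it has a sign when $f$ is convex.

## 3 Stationary states and steep slopes

The two phases are first distinguished by the existence of stationary states with finite mean. Call $\rho$ *regular* if the gradient process has a stationary, translation-invariant law with finite first moment, under which the spatial average of $u$ equals $\rho$ almost surely. The set $\mathcal S$ of regular slopes is symmetric.

**Lemma 3.1.** *(a) If $\rho\in\mathcal S$, then $(u^\rho(t))_{t\ge0}$ is uniformly integrable, and $\ell^{-1}\mathbb E|k^\rho(t,\ell)-k^\rho(t,0)|\to0$ as $t,\ell\to\infty$.*

*(b) Suppose that $t_n^{-1}\int_0^{t_n}\mathbb E|u^\rho(r)|\,dr$ is bounded for some $\rho$ and some $t_n\to\infty$. Along a subsequence, the laws of the field $u^\rho$ averaged over $[0,t_n]$ converge to a law with finite first moment, under which the spatial average lies in $\mathcal S$ almost surely. In particular $\mathcal S\ne\emptyset$.*

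*Proof.* For (a), let $d$ be the difference between $h^\rho$ and a solution whose gradient is stationary with slope $\rho$. In Lemma 2.2(c), let $t\to\infty$ and then $\ell\to\infty$. The $L^1$ ergodic theorem gives $\mathbb E|\nabla d(t)|\to0$, and both claims follow.

For (b), the averaged laws are tight on $\mathbb R^{\mathbb Z}$. By the Feller property and Fatou's lemma, a limit $\mu$ is stationary and translation invariant, with finite first moment. The spatial average of $u$ is conserved under $\mu$, since $h(t,\cdot)-h(0,\cdot)$ is a stationary sequence. Conditioning $\mu$ on this average shows that almost every value of it is regular. ∎

### 3.1 Negative $w$

**Proposition 3.2.** *If $w<0$, then $\mathcal S=\emptyset$ and $V_0(t)/t\to\infty$.*

*Proof.* Since $j$ is odd, Lemma 2.3 gives $\Gamma_\rho(t)+\Gamma_{-\rho}(t)\ge2|w|t$. For the first claim it thus suffices to show that $\Gamma_\rho(t)=o(t)$ for $\rho\in\mathcal S$.

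For such $\rho$, Lemmas 2.3 and 3.1(a) give $V_\rho(t)\lesssim t$. Fix $R>1$ and let $\ell=\lceil R\sqrt t\rceil$. Let $\bar k$ be the average of $k=k^\rho(t)$ over $[0,\ell)$, and $\bar\gamma$ that of $\gamma=\gamma(t)$ over $(-\ell,0]$. By stationarity,
$$\Gamma_\rho(t)=\mathbb E[(k-\bar k)\gamma]+\mathbb E[k\bar\gamma].$$
By Lemma 3.1(a), $\|k-\bar k\|_1=o(\sqrt t)$. Interpolating with the $L^2$ bound gives the same in $L^{3/2}$. Since $\|\gamma\|_3\lesssim\sqrt t$, the first term is $o(t)$.

The covariance of $\gamma(t,0)$ and $\gamma(t,x)$ is at most $2Dt$ times the probability that the two walks meet within time $t$. Hence $\|\bar\gamma\|_2^2\lesssim t/R$, and the second term is $O(t/\sqrt R)$. As $R$ is arbitrary, $\mathcal S=\emptyset$.

By Lemma 3.1(b), the time averages of $\mathbb E|u^0|$ now tend to infinity. Since $V_0'=2|w|\,\mathbb E|u^0|+O(1)$, the second claim follows. ∎

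### 3.2 Positive $w$

Let $w>0$. Since $V_0\ge0$ and $V_0'=-2w\,\mathbb E|u^0|+O(1)$, the time averages of $\mathbb E|u^0|$ are bounded. So $\mathcal S\ne\emptyset$, and we define $\rho_*=\sup\mathcal S\ge0$.

**Proposition 3.3.** *For all $\rho$ and all $p>1$,*
$$\|k^\rho(t)\|_p\lesssim(1+t)^{1/2},\qquad\mathbb E|u^\rho(t)|^p\lesssim(1+t)^{(p-1)/2}.\tag{3.1}$$
*Moreover $\rho_*<\infty$, and the family $\{u^\rho(t):t\ge0,\ |\rho|\le\rho_*\}$ is uniformly integrable. Uniformly in $|\rho|\le\rho_*$, one has $\mathbb Eu^\rho(t)^2=o(\sqrt t)$ and $V_\rho(t)=o(t)$.*

*Proof.* Apply Lemma 2.5 to $f(z)=z^{2n}$ and add the two orientations of an edge. The first two terms cancel and the third is non-positive. Thus $\frac d{dt}\mathbb E(h^0)^{2n}\lesssim1+\mathbb E(h^0)^{2n-2}$, which gives the first bound for $\rho=0$. By (2.1), $k^\rho-k^0=\rho\,\mathbb E[X_t(0)\mid\mathcal G]$ at the origin, so Lemma 2.1(a) extends it to all $\rho$. The second bound follows from (2.3) with $T=1$.

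Suppose that $u=u^\rho(t)$ is uniformly integrable in $t$. For $R>0$,
$$\mathbb Eu^2\le t^{1/4}\,\mathbb E|u|+R\sqrt t\,\mathbb E\big[|u|;|u|>t^{1/4}\big]+\frac{\mathbb E|u|^3}{R\sqrt t}.$$
By (3.1) this gives $\mathbb Eu^2=o(\sqrt t)$, and Lemma 2.4 then gives $V_\rho(t)=o(t)$.

This applies to $\rho\in\mathcal S$ and yields $\Gamma_\rho(t)=o(t)$. Lemma 2.3 then forces $2D\rho\le w+\|\varphi\|_\infty$, so $\rho_*<\infty$. Finally, $u^\rho$ is monotone in $\rho$, so $\mathbb E|u^{\rho}(t)-u^{\rho'}(t)|=|\rho-\rho'|$. Uniform integrability therefore passes from $\mathcal S$ to $\pm\rho_*$, and then uniformly to all slopes in between. ∎

This proves Theorem 1.3(b).

*Proof of Theorem 1.3(c), and of $\rho_*>0$.* By symmetry let $\rho=\rho_*+\alpha$ with $\alpha>0$. Write $\langle\cdot\rangle$ for the expectation averaged over times in $[0,t]$. Put $u=u^{\rho_*}$ and $\delta=u^\rho-u$, so that $\delta\ge0$ and $\mathbb E\delta=\alpha$.

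We first show that $\langle\delta\wedge1\rangle\to0$. Let $(U,U')$ be a subsequential limit of the averaged law of $(u,u^\rho)$ at the origin. Uniform integrability gives $\mathbb EU=\rho_*$, and Lemma 3.1(b) gives $\mathbb EU'\le\rho_*$. Since $U\le U'$, the two are equal.

Now use (1.4), the identity $|u+\delta|-|u|=\delta-2\min\{\delta,u_-\}$, and the uniform integrability of $u$. We obtain
$$\langle j(u^\rho)\rangle=\langle j(u)\rangle+D\alpha+o(1),\qquad\langle e(u^\rho)\rangle=\langle e(u)\rangle+w\alpha+o(1).$$
Since $V_{\rho_*}(t)=o(t)$, Lemma 2.3 gives $\langle e(u)\rangle=\rho_*\langle j(u)\rangle+o(1)$. With $Q=\langle j(u)\rangle+D\rho-w$, the same lemma yields
$$V_\rho(t)/t=2\alpha Q+o(1),\qquad\Gamma_\rho(t)/t\ge Q+D\alpha+o(1).$$
As $\mathbb E\gamma(t)^2=2Dt$, it follows that
$$t^{-1}\,\mathbb E\big(k^\rho(t)-\alpha\gamma(t)\big)^2\le2\alpha Q-2\alpha(Q+D\alpha)+2D\alpha^2+o(1)=o(1).$$
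Rescaled coalescing walks converge to coalescing Brownian motions, jointly with their coalescence times [Arr, FINR]. This proves (c).

In particular $V_\rho(t)/t\to2D\alpha^2$, so $Q\to D\alpha$. That is,
$$D\rho_*+\langle j(u^{\rho_*})\rangle\longrightarrow w.\tag{3.2}$$
If $\rho_*$ were $0$, the left side would vanish by symmetry. Hence $\rho_*>0$. ∎

## 4 Convergence to the Brownian Castle

Throughout this section $w<0$, and restarted solutions are started flat. We write
$$V=V_0,\qquad m(t)=\mathbb E|u^0(t)|,\qquad\sigma(t)=1+\sqrt{V(t)/t}.$$
We first prove convergence to BC with the normalisation $\sigma(N)\sqrt N$. We then use that convergence to compute $\sigma$.

### 4.1 Slow variation

**Lemma 4.1.** *One has $\sigma(t)\to\infty$. For $1\le T\le t$,*
$$\sigma(t)^2=2|w|\,m(t)+O(\sigma(t)),\qquad|\sigma(t)-\sigma(T)|\lesssim1+\log(t/T),$$
$$\mathbb Eu^0(t)^2\lesssim\sigma(t)^2\sqrt t,\qquad\mathbb E|u^0(t)-u^{[T]}(t)|\lesssim\big(\sigma(t)+\log(t/T)\big)\big(1+\log(t/T)\big).$$

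*Proof.* The first claim is Proposition 3.2. Since $V'=2|w|m+O(1)$, we have $\sup_{r\le t}V(r)\lesssim\sigma(t)^2t$. Then (2.3) with $p=1$ gives $|m(t)-m(r)|\lesssim\sigma(t)\sqrt{t/r}$ for $0<r\le t$. Averaging over $r$ proves the formula for $\sigma^2$.

For $T\le t\le2T$, (2.3) gives $|m(t)-m(T)|\lesssim\sigma(T)$. Hence $|\sigma(t)^2-\sigma(T)^2|\lesssim\sigma(t)+\sigma(T)$, that is, $|\sigma(t)-\sigma(T)|\lesssim1$. Iterating proves the second estimate. Inserting it in (2.3), with $p=2$ and $p=1$, gives the last two. ∎

The next lemma says that the contribution of a single scale to the total variation cannot concentrate on unlikely events.

**Lemma 4.2.** *Let $2\le T\le t$ and $\ell=\lceil\sqrt T\rceil$. For every interval $\mathcal B$ of $\ell$ sites and every $\mathcal G$-measurable $W\in[0,2]$,*
$$\mathbb E\Big[\frac W\ell\sum_{x\in\mathcal B}\big|u^{[T]}(t,x)-u^{[T/2]}(t,x)\big|\Big]\lesssim\sigma(T)\,(\mathbb EW)^{1/8}.$$

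*Proof.* Apply (2.1) from time $s=t-T/2$, when the difference $\xi$ of the two solutions has the law of $h^0(T/2)$. Let $\mathcal A$ be the set of ancestors of $\mathcal B\cup(\mathcal B+1)$. The left side is at most
$$\frac2\ell\,\mathbb E\Big[W\sum_{y\in\mathcal A}|\xi(y)|\Big]\le\frac2\ell\Big(\mathbb E\sum_{y\in\mathcal A}\xi(y)^2\Big)^{1/2}\big(\mathbb E[|\mathcal A|W^2]\big)^{1/2}.$$
By mass transport and Lemma 2.1,
$$\mathbb E\sum_{y\in\mathcal A}\xi(y)^2\le\mathbb E\big[\xi(0)^2(|I_t(0)|+\ell);\,0\text{ survives}\big]\lesssim\sigma(T)^2T.$$
By Hölder's inequality, it remains to show that $|\mathcal A|$ is bounded in $L^{4/3}$.

Except with probability $O(n^{-2})$, the set $\mathcal A$ lies within distance $n^{1/4}\ell$ of $\mathcal B\cup(\mathcal B+1)$. Cut this region into at most $n/2$ intervals of diameter $O(n^{-3/4}\ell)$. If $|\mathcal A|>n$, then at least $n/2$ survivors share their interval with another survivor. By Lemma 2.1(c), the mean number of such survivors is $O(n^{-1/2})$. Thus $\mathbb P(|\mathcal A|>n)\lesssim n^{-3/2}$, which suffices. ∎

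### 4.2 An approximate duality

Let $N\to\infty$, and abbreviate $\sigma=\sigma(N)$ and $A=\sigma\sqrt N$. A *configuration* $\zeta$ consists of particles at sites $z_1<z_2<\dots$ carrying real charges $\lambda_1,\lambda_2,\dots$. Set
$$H(h,\zeta)=\exp\Big(\mathrm i\sum_a\lambda_ah(z_a)\Big),\qquad|\zeta|^2=\sum_a\lambda_a^2.$$
Under $\mathbf E$, let the particles of $\zeta_\tau$ perform coalescing walks that jump to each neighbour at rate $D$. Charges add upon coalescence.

**Proposition 4.3.** *Fix $n$ and $\varepsilon>0$. Let $h(0,\cdot)$ be stationary and independent of the clocks, with $\|h(0,0)\|_2\le A/\varepsilon$. Let $\zeta_0$ have at most $n$ particles, with charges bounded by $1/(\varepsilon A)$. Then, for $\varepsilon N\le r_0\le r_1\le N/\varepsilon$,*
$$\Big\|\,\mathbb E\big[H(h(r_1),\zeta_0)\,\big|\,\mathcal F_{r_0}\big]-\mathbf E\Big[H(h(r_0),\zeta_{r_1-r_0})\,e^{-\frac{\sigma^2}2\int_0^{r_1-r_0}|\zeta_\tau|^2d\tau}\Big]\Big\|_1\lesssim\frac{\log\sigma}\sigma.$$

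*Proof.* Let $T_0=N\sigma^{-4}$. Compare $h$ with $h^0$ by Lemma 2.2(b), and use Lemma 4.1. For $r\in[r_0,r_1]$ this gives
$$\mathbb E|u(r)|\lesssim\sigma^2,\qquad\mathbb Eu(r)^2\lesssim\sigma^2\sqrt N,\qquad\mathbb E|u(r)-u^{[T_0]}(r)|\lesssim\sigma\log\sigma.\tag{4.1}$$

**Step 1: the dual kernel.** Describe $\zeta_\tau$ by the partition of the initial particles into clusters and by the vector $z$ of cluster positions. Let $p_\tau$ be its law, weighted by the exponential factor in the statement. Extend $p_\tau$ by zero to vectors $z$ that are not strictly increasing. Let $G_\tau$ be the sum of $|p_\tau(z+e_a)-p_\tau(z)|$ over all partitions, all $z$ and all coordinate directions $e_a$. We claim that
$$\int_0^{N/\varepsilon}G_\tau\,d\tau\lesssim\sqrt N.\tag{4.2}$$

Between coalescences, the weight decays at a constant rate. By the Karlin–McGregor formula [KM], the kernel of walks killed upon collision is $\det[P_\tau(z_a-z'_b)]$, where $P$ is the one-particle kernel. This determinant vanishes when two coordinates of $z$ agree, and its gradient has $\ell^1$ norm $O((1+\tau)^{-1/2})$. Decompose $p_\tau$ according to the last coalescence. There are fewer than $n$ coalescences in all, so (4.2) follows.

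**Step 2: the generator.** Let $\Xi$ be $\mathcal F_{r_0}$-measurable with $|\Xi|\le1$. It suffices to bound the increment over $[r_0,r_1]$ of
$$r\mapsto\sum_\zeta p_{r_1-r}(\zeta)\,\mathbb E\big[\Xi\,H(h(r),\zeta)\big].$$
Apply Lemma 2.5 to $H$ as a function of $h(z_a)$. Write $v=h(y)-h(z_a)$, and let $\zeta^{a\to y}$ be obtained by moving particle $a$ to $y$. The first term of the lemma cancels the generator of the walks. In the third term we use
$$H(\zeta^{a\to y})-H(\zeta)=H(\zeta)\big(\mathrm i\lambda_av+O(\lambda_a^2v^2)\big).$$
Since $\sigma^2=2|w|m(N)+O(\sigma)$, the derivative in $r$ equals $\sum_\zeta p_{r_1-r}(\zeta)\,\mathbb E[\Xi\,\mathcal E(\zeta)]$, where
$$\mathcal E(\zeta)=\sum_a\sum_{y=z_a\pm1}\Big[\frac{\mathrm i\lambda_a}2\varphi(v)\big(H(\zeta)+H(\zeta^{a\to y})\big)-\frac{|w|}2\lambda_a^2\big(|v|-m(N)\big)H(\zeta)+O\Big(\frac{v^2}{A^3}+\frac\sigma{A^2}\Big)\Big].\tag{4.3}$$
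By (4.1), the last term integrates to $O(1/\sigma)$.

If $y$ is vacant, the first term changes sign when $(\zeta,y)$ is replaced by $(\zeta^{a\to y},z_a)$. If $y$ is occupied, the extension of $p$ vanishes at the shifted vector. In both cases the first term contributes $O(G_{r_1-r}/A)$, which integrates to $O(1/\sigma)$ by (4.2).

Consider now the second term. Times $r<r_0+T_0$ contribute $O(T_0\sigma^2/A^2)=O(\sigma^{-4})$. For later times, fix the partition and the index $a$, and let $x$ be $z_a$ or $z_a-1$. Write $p=p_{r_1-r}$ and $G=G_{r_1-r}$. We will show that
$$\Big|\sum_zp(z)\,\mathbb E\big[\Xi\,(|u(r,x)|-m(N))\,H(h(r),\zeta)\big]\Big|\lesssim\sigma\log\sigma+\sigma\sqrt{T_0}\,G.\tag{4.4}$$
Multiplying by $A^{-2}$ and integrating in $r$ then completes the proof.

**Step 3: self-averaging of the total variation.** Let $T_l=2^{-l}T_0$, and let $l_*$ be such that $T_{l_*}\in[1,2)$. For $l<l_*$ set
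$$U_l(x)=|u^{[T_l]}(r,x)|-|u^{[T_{l+1}]}(r,x)|.$$
By (4.1) and Lemma 4.1,
$$|u(r,x)|-m(N)=\sum_{l<l_*}\big(U_l(x)-\mathbb EU_l\big)+\mathcal R,\qquad\mathbb E|\mathcal R|\lesssim\sigma\log\sigma,$$
and $\mathbb E|U_l|\lesssim\sigma(T_l)\lesssim\sigma+l$.

Fix $l$, and put $T=T_l$ and $\ell=\lceil\sqrt T\rceil$. The field $U_l$ is independent of $\mathcal F_{r-T}$, and $\Xi\,H(h(r-T),\zeta)$ is $\mathcal F_{r-T}$-measurable. So the $l$-th term contributes at most
$$\sum_zp(z)\,\mathbb E\big[(|U_l(x)|+\mathbb E|U_l|)\,\Theta(z)\big],\qquad\Theta(z)=\big|H(h(r),\zeta)-H(h(r-T),\zeta)\big|.\tag{4.5}$$
Here $\Theta$ is defined by the same formula for every integer vector $z$. Replace $p(z)$ by the average of $p(z-be_a)$ over $0\le b<\ell$. This costs $O(\ell G\sigma(T))$. Shift the summation variable, and apply Lemma 4.2 with $W(z)=\max_{0\le b<\ell}\Theta(z+be_a)$. It follows that (4.5) is at most a constant times
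$$\sigma(T)\Big(\sqrt T\,G+\sup_z\,(\mathbb EW(z))^{1/8}\Big).\tag{4.6}$$

To bound $\mathbb EW$, compare $h$ with the solution restarted at time $r-T$. By (2.1) and mass transport,
$$\mathbb E|h(r,0)-h(r-T,0)|\le\sqrt{V(T)}+\mathbb E\big[|u(r-T,0)|\,|Y_r(0)|\big]\lesssim(\sigma(T)+\sigma^2)\sqrt T.$$
By (4.1), the oscillations of $h(r)$ and $h(r-T)$ over $\ell$ sites have mean $O(\ell\sigma^2)$. Hence
$$\mathbb EW\lesssim A^{-1}(1+l)\,\sigma^2\sqrt{T_l}\lesssim2^{-l/4}.$$
Summing (4.6) over $l$ gives $O(\sigma+\sigma\sqrt{T_0}\,G)$, which proves (4.4). ∎

### 4.3 The scaling limit

**Proposition 4.4.** *Theorem 1.2(b) holds with $A$ in place of $a_N$. The sites $\lfloor\ell_Nx\rfloor$ may be replaced by any sites $z_N$ with $z_N/\ell_N\to x$.*

*Proof.* First let $\mathfrak h_0$ be continuous and periodic. Start from $A\,\mathfrak h_0(\cdot/\ell_N+U)$, where $U$ is uniform over a period. This initial condition is stationary.

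Fix points $(t_a,x_a)$ and charges $\theta_a/A$, and take $\varepsilon<\min_at_a$. Apply Proposition 4.3 between consecutive times $Nt_a$, starting from the latest, adding a particle at each of them, and stopping at time $\varepsilon N$. By (2.1),
$$h(\varepsilon N,z)=h^0(\varepsilon N,z)+\mathbb E\big[h(0,X_{\varepsilon N}(z))\,\big|\,\mathcal G\big].$$
Lemmas 2.1(a) and 4.1 show that $h(\varepsilon N,z)/A-\mathfrak h_0(z/\ell_N+U)$ tends to zero in $L^1$, uniformly in $z$, as $N\to\infty$ and then $\varepsilon\to0$.

Now use the convergence of coalescing walks together with $\sigma^2N=A^2$. The joint characteristic function of the rescaled heights, conditioned on $U$, converges in $L^1$ to
$$\mathbf E\exp\Big(\mathrm i\sum_a\theta_a\,\mathfrak h_0(B^{t_a,x_a}(0)+U)-\frac12\sum_{f}|f|\,\theta_f^2\Big).$$
Here $f$ runs over the edges of the forest, $|f|$ is the duration of $f$, and $\theta_f$ is the sum of the $\theta_a$ whose path contains $f$. This is the characteristic function of BC. The dynamics contracts the supremum norm, so the conditional characteristic functions are equicontinuous in $U$. They therefore converge at $U=0$.

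A bounded continuous function agrees on $[-R,R]$ with a periodic one of the same supremum norm. By (2.1) and Lemma 2.1(a), the effect of this modification vanishes as $R\to\infty$, uniformly in $N$. Finally, a bounded càdlàg function lies between two bounded continuous functions that are arbitrarily close in $L^1_{\mathrm{loc}}$. We conclude by monotonicity, since $B^{t,x}(0)$ has a density. ∎

### 4.4 The logarithmic correction

*Proof of Theorem 1.2.* Part (a) gives $A\sim a_N$, so (b) follows from (a) and Proposition 4.4. To prove (a), fix a large $M$ and set
$$T=N/M,\qquad J=\sigma\sqrt T,\qquad\beta=\frac1{\pi\sqrt{2D}}.$$
Write $u=u^0(N)$, $u'=u^{[T]}(N)$ and $\xi=h^0(N-T)$. All limits are taken as $N\to\infty$, and the constants in the limiting bounds do not depend on $M$. We will show that $u-u'$ consists almost entirely of the large jumps of $u$.

Let $\Delta_x$ be the increment over a distance $x>0$ of BC started flat, at time $1-1/M$. It is a centred Gaussian variable with random variance $2\min\{\tau_x,1-1/M\}$. Here $\mathbb P(\tau_x>a)=\mathbb P(|Z|<x/\sqrt{2a})$ with $Z$ standard normal. Integrating this tail gives
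$$\mathbb E|\Delta_x|=\tfrac2\pi\,x\log\tfrac1x+O(x)\quad(x\le1),\qquad\mathbb E\big[|\Delta_x|\wedge b\big]\lesssim x\big(1+\log_+\tfrac bx\big).\tag{4.7}$$
By Proposition 4.4, $(\xi(\ell)-\xi(0))/A$ converges in law to $\Delta_x$ whenever $\ell/\ell_N\to x$. These variables are bounded in $L^2$, so first moments converge too.

**Step 1: the distance between $u$ and $u'$.** Apply Lemma 2.2(c) with $\ell=\lfloor\ell_Nx\rfloor$, where $x=1/(\sqrt M\log M)$. By (4.7), the first term divided by $\sigma$ converges to $\beta\log M+O(\log\log M)$. The second term divided by $\sigma$ has upper limit $O(\sqrt M\,x\log\frac1x)=O(1)$. Thus
$$\limsup\sigma^{-1}\,\mathbb E|u-u'|\le\beta\log M+C\log\log M.\tag{4.8}$$

**Step 2: the large jumps of $u$.** Choose an even convex $\Phi\in C^2$ with $\Phi=0$ on $[-J,J]$, $\Phi'=1$ on $[2J,\infty)$ and $\Phi''\lesssim1/J$. Write $h=h^0(r)$, and for $\ell\ge0$ set
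$$F(r,\ell)=\mathbb E\,\Phi(h(\ell)-h(0)),\qquad\Psi(r,\ell)=\mathbb E\Big[\varphi(\nabla h(\ell))\big(\Phi'(h(\ell)-h(0))+\Phi'(h(\ell+1)-h(0))\big)\Big].$$
Apply Lemma 2.5 at the sites $\ell$ and $0$, which contribute equally by reflection symmetry. The third term of the lemma is non-negative. So, for $\ell\ge1$,
$$\partial_rF(r,\ell)\ge2D\big(F(r,\ell+1)+F(r,\ell-1)-2F(r,\ell)\big)+\Psi(r,\ell)-\Psi(r,\ell-1)-C/J.$$
Also $F(r,0)=0$. For $r\in[N-T,N]$, Markov's inequality gives $|\Psi(r,\ell)|\lesssim\min\{1,(\ell+1)\sigma^2/J\}$.

Let $\kappa_\tau(\ell)$ be the kernel of the walk that starts at $1$, jumps to each neighbour at rate $2D$, and is killed at $0$. By the reflection principle and the standard bounds on differences of the heat kernel,
$$\sum_\ell|\nabla\kappa_\tau(\ell)|\lesssim\frac1{1+\tau},\qquad\sum_\ell\kappa_\tau(\ell)+\sum_\ell(\ell+1)|\nabla\kappa_\tau(\ell)|\lesssim\frac1{\sqrt{1+\tau}}.$$
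Duhamel's formula and a summation by parts give
$$F(N,1)\ge\sum_\ell\kappa_T(\ell)F(N-T,\ell)-C\int_0^T\Big(\min\Big\{\frac1\tau,\frac\sigma{\sqrt{\tau T}}\Big\}+\frac1{J\sqrt\tau}\Big)d\tau.$$
The integral is $O(\log\sigma)=o(\sigma)$.

Under the probability measure $\ell\kappa_T(\ell)$, the variable $z=\ell/\sqrt{2DT}$ converges in law, with limiting density proportional to $z^2e^{-z^2/4}$. Since $\Phi\ge(|\cdot|-2J)_+$, (4.7) with $x=z/\sqrt M$ and $b=2/\sqrt M$ gives
$$\liminf\frac{F(N-T,\ell)}{\sigma\ell}\ge\beta\log M-C(1+|\log z|),$$
locally uniformly in $z>0$. Since $\Phi\le(|\cdot|-J)_+$, Fatou's lemma yields
$$\liminf\sigma^{-1}\,\mathbb E(|u|-J)_+\ge\beta\log M-C.\tag{4.9}$$
On the other hand, Lemma 4.1 gives
$$\limsup\sigma^{-1}\,\mathbb E(|u'|-J)_+\le\limsup\frac{\mathbb E(u')^2}{\sigma J}\le C.\tag{4.10}$$

**Step 3: conclusion.** Write $|u|-|u'|=a+b$, where $a=|u|\wedge J-|u'|\wedge J$ and $b=(|u|-J)_+-(|u'|-J)_+$. These two have the same sign, so $|a|+|b|\le|u-u'|$. It follows that
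$$2b-|u-u'|\le|u|-|u'|\le|u-u'|.$$
Take expectations and use (4.8)–(4.10). This gives
$$\limsup\Big|\frac{m(N)-m(N/M)}{\sigma}-\beta\log M\Big|\lesssim\log\log M.$$
By Lemma 4.1, $\sigma(t)=\sqrt{2|w|m(t)}+O(1)$ and $\sigma(N/M)\sim\sigma$. Therefore, for all large $N$,
$$\sigma(N)-\sigma(N/M)=|w|\beta\log M+O(\log\log M).$$
Sum along $N,N/M,N/M^2,\dots$ and then let $M\to\infty$. We obtain $\sigma(N)\sim|w|\beta\log N$, which is (a). ∎

## 5 The Edwards–Wilkinson phase

In this last section $w>0$, and all slopes lie in $[-\rho_*,\rho_*]$. By Lemma 2.4, the task is to bound the second moment of the gradient. Proposition 3.3 gives only $V_\rho(t)=o(t)$, with no rate. We will improve this by an induction over scales.

### 5.1 Large jumps are rare

Chebyshev's inequality loses exactly the factor that the induction needs. The following lemma gains it back: a large fluctuation requires two independent unlikely events. We have not optimised the exponents.

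**Lemma 5.1.** *Let $\delta\in(0,1)$, $n=\lceil\delta^{-3}\rceil$, $\tau\ge1$ and $T=(n+1)\tau$. If $V_\rho(\tau)\le\delta^{45}\tau$, then*
$$\mathbb E\big(|u^\rho(T)|-\delta\sqrt T\big)_+\lesssim\delta^{55},\qquad\mathbb E\big(|u^\rho(T)|-\delta\sqrt T\big)_+^2\lesssim\delta^{51}\sqrt T.$$

*Proof.* Let $h_l$ be the solution started from $x\mapsto\rho x$ at time $(l-1)\tau$. The fields $\xi_l=(h_l-h_{l+1})(l\tau)$ have the law of $k^\rho(\tau)$. Apply (2.1) to each pair $(h_l,h_{l+1})$, with independent coins. This gives
$$k^\rho(n\tau,0)=\mathbb E[\Sigma\mid\mathcal G],\qquad\Sigma=\sum_{l=1}^n\xi_l(X_l),$$
where $X_l$ is the ancestor at time $l\tau$ of $(n\tau,0)$ for the $l$-th pair.

Put $a=\delta\sqrt T/4$. For $l<n$, let $E_l$ be the event that some $y$ with $|y|\le n\sqrt\tau$ and $|\xi_l(y)|>a/(2n)$ survives from time $l\tau$ to time $(l+1)\tau$. Let $E_n=\{|\xi_n(0)|>a/(2n)\}$. If $|\Sigma|>a$, then at least one of the following occurs:

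1. $|\xi_l(X_l)|>a/4$ for some $l$;
2. $|X_l|>n\sqrt\tau$ for some $l$;
3. $E_l\cap E_{l'}$ holds for some $l,l'$ with $|l-l'|\ge2$.

By Lemma 2.2(a), (3.1) and Lemma 2.1(a), the first two have probability smaller than any power of $\delta$. By Lemma 2.1(b) and Chebyshev's inequality,
$$\mathbb P(E_l)\lesssim n\cdot V_\rho(\tau)\,n^2/a^2\lesssim\delta^{37}.$$
The event $E_l$ depends only on the clocks and coins in $((l-1)\tau,(l+1)\tau]$. So the third possibility has probability $\lesssim n^2\delta^{74}\lesssim\delta^{68}$.

Since $\|\Sigma\|_{17}\lesssim n\sqrt\tau$, the inequalities of Jensen and Hölder give
$$\mathbb E\big(|k^\rho(n\tau)|-a\big)_+\lesssim\delta^{61}\sqrt\tau.$$
Now compare $h^\rho$ with $h_{n+1}$ at time $T$. By Lemma 2.2(b),
$$\mathbb E(|u^\rho(T)|-4a)_+\le\mathbb E(|u^\rho(\tau)|-2a)_++C\delta^{61}.$$
By (3.1), the first term on the right is $\lesssim(\sqrt\tau/a)^{p-1}\lesssim\delta^{(p-1)/2}$ for every $p$. This proves the first bound. The second follows by interpolation with the case $p=15$ of (3.1). ∎

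**Proposition 5.2.** *If $\bar\rho<\rho_*$, the family $\{u^\rho(t)^2:t\ge0,\ |\rho|\le\bar\rho\}$ is uniformly integrable.*

*Proof.* We will choose $\eta$ small and then $T_0$ large. Implicit constants depend on neither. Set
$$\delta(t)=\eta\,(T_0/t)^{1/100},\qquad\Lambda(t)=\big\{|\rho|\le\bar\rho+C_0\sqrt{\delta(t)}\big\},\qquad T_1=\eta^{-4}T_0,$$
where $C_0=1/(2^{1/200}-1)$. For small $\eta$, the set $\Lambda(T_0)$ lies in $[-\rho_*,\rho_*]$. If $\rho\in\Lambda(t)$, then $\rho\pm\sqrt{\delta(t)}\in\Lambda(t/2)$. We prove by induction that
$$V_\rho(t)\le\delta(t)^{50}\,t=\eta^{50}\sqrt{T_0t}\qquad\text{for }t\ge T_0,\ \rho\in\Lambda(t).\tag{5.1}$$

By Proposition 3.3, for fixed $\eta$ the quantity
$$\omega=\sup_{|\rho|\le\rho_*}\Big(\sup_{r\le2T_1}\mathbb Eu^\rho(r)^2+\sup_{r\ge0}\mathbb E\min\big\{u^\rho(r)^2,\sqrt{2T_1}\,|u^\rho(r)|\big\}\Big)$$
is $o(\sqrt{T_0})$ as $T_0\to\infty$.

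Assume (5.1) for all times in $[T_0,t/2]$; there is nothing to assume if $t<2T_0$. Let $\rho\in\Lambda(t)$ and $r\le t$. If $r\le2T_1$, then $\mathbb Eu^\rho(r)^2\le\omega$. Otherwise let $r_l=2^{-l}r$ for $0\le l\le l_*$, where $r_{l_*}\in(T_1,2T_1]$. Define
$$\delta_l=\delta(r_l),\qquad J_l=\delta_l\sqrt{r_l},\qquad\rho_0=\rho,\qquad\rho_{l+1}=\rho_l+\sqrt{\delta_l}.$$
Then $\rho_l\in\Lambda(r_l)$ for all $l$.

Compare $h^{\rho_l}$ at time $r_l$ with the solution restarted at time $r_l/2$ from the steeper slope $\rho_{l+1}$. Lemma 2.2(d) and (5.1) give, for every $J$,
$$\mathbb E\big(u^{\rho_l}(r_l)-J\big)_+\le\mathbb E\big(u^{\rho_{l+1}}(r_{l+1})-J\big)_++C\delta_l^{49.5}.\tag{5.2}$$
Lemma 5.1 applies with $T=r_l$, $\delta=\delta_l$ and slope $\rho_l$. Indeed, for small $\eta$ the time $\tau=r_l/(n+1)$ lies in $[T_0,t/2]$, and (5.1) gives
$$V_{\rho_l}(\tau)/\tau\le\delta_l^{50}\sqrt{n+1}\le\delta_l^{45}.$$
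Iterate (5.2) $l$ times and then apply the lemma. Treating $-u$ symmetrically, we obtain
$$\mathbb E\big(|u^\rho(r)|-J_l\big)_+\lesssim\delta_l^{49.5},\qquad0\le l\le l_*.$$

Now use $\mathbb Eu^2=2\int_0^\infty\mathbb E(|u|-J)_+\,dJ$ with $u=u^\rho(r)$. The range $J\le J_{l_*}$ contributes $O(\omega)$. For $1\le l\le l_*$, the range $[J_l,J_{l-1}]$ contributes at most a constant times
$$J_l\,\delta_l^{49.5}=\sqrt{\delta_l}\;\eta^{50}\sqrt{T_0}.\tag{5.3}$$
By the second bound of Lemma 5.1, the range $J\ge J_0$ contributes at most a constant times
$$\delta(r)^{51}\sqrt r=\delta(r)\,\eta^{50}\sqrt{T_0}.\tag{5.4}$$
The $\delta_l$ form a geometric sequence bounded by $\eta$. Hence $\mathbb Eu^\rho(r)^2\lesssim\omega+\eta^{50.5}\sqrt{T_0}$ for all $r\le t$. By Lemma 2.4,
$$V_\rho(t)\lesssim\sqrt t\,\big(1+\omega+\eta^{50.5}\sqrt{T_0}\big).$$
This gives (5.1) at time $t$, once $\eta$ is small and $T_0$ is large.

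With $\eta$ and $T_0$ now fixed, (5.3) and (5.4) show that $\int_J^\infty\mathbb E(|u^\rho(r)|-J')_+\,dJ'$ is small when $J$ and $r$ are both large. For bounded $r$, use (3.1). This proves uniform integrability. ∎

### 5.2 The Gaussian limit

*Proof of Theorem 1.3(a) and (d).* Part (a) follows from Proposition 5.2 and Lemma 2.4.

Suppose now that $j(u)=Du$. Then (3.2) reads $2D\rho_*=w$. Fix $|\rho|<\rho_*$. By part (a) and (2.3),
$$\mathbb E|u^\rho(t)-u^{[T]}(t)|\lesssim T^{-1/4}\qquad\text{for }t\ge T\ge1.$$
Together with Proposition 5.2, this shows that $q(u^\rho(t))-q(u^{[T]}(t))\to0$ in $L^1$ as $T\to\infty$, uniformly in $t\ge T$. In particular $\bar q=\lim_t\mathbb Eq(u^\rho(t))$ exists, and it is positive by (A4). The field $u^\rho(T,\cdot)$ is a factor of the independent clocks, hence ergodic. Therefore
$$\frac1\ell\sum_{0\le x<\ell}q(u^\rho(t,x))\longrightarrow\bar q\quad\text{in }L^1\text{ as }t,\ell\to\infty.\tag{5.5}$$

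The drift of $k^\rho$ is now $D$ times its discrete Laplacian, so
$$k^\rho(t,x)=\sum_y\int_0^tP_{t-r}(x-y)\,dM_y(r).$$
The martingales $M_y$ have no common jumps, and $d\langle M_y\rangle=[q(u(y))+q(u(y-1))]\,dr$.

A linear combination of the variables $N^{-1/4}k^\rho(Nt_a,\lfloor\sqrt Nx_a\rfloor)$, with coefficients $\theta_a$, is thus the terminal value of a martingale. Its bracket is
$$N^{-1/2}\int\sum_yf_N(r,y)^2\big[q(u(r,y))+q(u(r,y-1))\big]\,dr,$$
where $f_N(r,y)=\sum_a\theta_a\mathbf 1_{r<Nt_a}P_{Nt_a-r}(\lfloor\sqrt Nx_a\rfloor-y)$. Times within $\varepsilon N$ of $0$ or of some $Nt_a$ contribute $O(\sqrt\varepsilon)$ in $L^1$. On the remaining times, use the local central limit theorem and (5.5). The bracket converges in $L^1$ to $2\bar q\iint f^2$, where $f$ is the same combination of heat kernels for $\partial_t-D\partial_x^2$.

The jumps of the martingale are $O(N^{-1/4}|f_N|(1+|u|))$, with $f_N$ bounded and $N^{-1/2}\int\sum_yf_N^2\,dr\lesssim1$. Proposition 5.2 therefore gives the Lindeberg condition. By the martingale central limit theorem [JS, Ch. VIII], the linear combination converges to a centred Gaussian variable with variance $2\bar q\iint f^2$. This is the law of the corresponding combination for the stochastic heat equation in (d). ∎
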